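\documentclass[11pt]{amsart}

\usepackage{amssymb, mathtools}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}
\newtheorem{casex}{Case}
\newenvironment{case}[1]{\renewcommand\thecasex{#1}\casex}{\endcasex}
\newtheorem*{restatevanish}{Theorem \ref{main:vanish}}
\newtheorem*{restatesharp}{Theorem \ref{main:sharp}}
\newtheorem*{restateshift}{Theorem \ref{main:shift}}

\theoremstyle{remark}
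\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\id}{id}
\newcommand\RH{\widetilde{\HH}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bbA{\mathbb{A}}
\newcommand\Tits{\mathcal{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\bB{\mathbf{B}}
\newcommand\bG{\mathbf{G}}
\newcommand\bL{\mathbf{L}}
\newcommand\bM{\mathbf{M}}
\newcommand\bP{\mathbf{P}}
\newcommand\bT{\mathbf{T}}
\newcommand\bU{\mathbf{U}}
\newcommand\bX{\mathbf{X}}
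\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{\texttt{arXiv:#1}}}

\title[The optimal vanishing range for Steinberg homology]{The optimal vanishing range for the Steinberg homology of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a connected reductive group of semisimple rank $n$ over an arbitrary field, we prove that
homology with coefficients in the Steinberg representation is zero in all degrees below $n$.
This improves the range of about $n/2$ due to Ash--Putman--Sam and Miller--Patzt--Putman.  It is
optimal for every such group, provided the field is not algebraic over a finite field.  Over
infinite fields we also describe the homology from degree $n$ onward in terms of pairs of disjoint
apartments in the Tits building.
\end{abstract}

\maketitle
\thispagestyle{empty}

\tableofcontents

\section{Introduction}
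\label{section:introduction}

Let $\bG$ be a connected reductive group over a field $k$.  The homology of the discrete group
$\bG(k)$ with coefficients in its Steinberg representation measures the part of the homology of
$\bG(k)$ that is not accounted for by its proper parabolic subgroups.  Miller--Patzt--Putman
\cite{MPP} showed that it is zero in low degrees, up to about half the semisimple rank for the
classical root systems.  In this paper we show that it is zero in every degree below the
semisimple rank.  The proof treats all root systems at once and involves no induction on the rank.

\subsection{Tits building and Steinberg representation}

Denote by $n$ the semisimple $k$-rank of $\bG$.  The proper parabolic $k$-subgroups of $\bG$, ordered
by reverse inclusion, are the simplices of an $(n-1)$-dimensional complex $\Tits(\bG)$, the
\emph{Tits building}.  Its reduced homology is concentrated in the top degree \cite{Solomon}.  For a
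commutative ring $\bbF$, the \emph{Steinberg representation} is the $\bG(k)$-module
\[\St(\bG;\bbF) = \RH_{n-1}(\Tits(\bG);\bbF).\]
We abbreviate $\St(\bG;\Z)$ to $\St(\bG)$.  Each maximal $k$-split torus determines an $(n-1)$-sphere in
$\Tits(\bG)$ called an \emph{apartment}.  The fundamental classes of these spheres, the
\emph{apartment classes}, generate $\St(\bG)$.

\begin{example}
For $\bG = \GL_{n+1}$, the vertices of $\Tits(\bG)$ are the nonzero proper subspaces of $k^{n+1}$ and
the simplices are the flags.  An apartment comes from a decomposition of $k^{n+1}$ as a direct sum of
lines, and its vertices are the sums of the nonempty proper subsets of these lines.
\end{example}

\subsection{Earlier vanishing theorems}

Ash--Putman--Sam \cite{APS} proved a vanishing theorem of slope $1/2$ for the split classical
groups.  Other proofs for $\GL_n$ were found by Miller--Nagpal--Patzt \cite{MNP} and, for semi-local
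rings with infinite residue fields, by Galatius--Kupers--Randal-Williams \cite{GKRW}.  The main
theorem of \cite{MPP} covers all reductive groups.  It says that
$\HH_i(\bG(k);\St(\bG;\bbF)) = 0$ for $i \leq b$, where for an irreducible relative root system of rank $n$
the bound $b$ is as follows:\footnote{For $\SO_{n,n}$, the bound in \cite{APS} is $\lfloor (n-2)/2 \rfloor$.
It is remarked in \cite{MPP} that further work would give $b=1,1,2$ in types $\mathrm{E}_6,\mathrm{E}_7,\mathrm{E}_8$.}
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
\text{type} & \mathrm{A}_n & \mathrm{B}_n,\ \mathrm{C}_n,\ \mathrm{BC}_n & \mathrm{D}_n & \text{exceptional} \\
\hline
b & \lfloor (n-1)/2 \rfloor & \lfloor (n-2)/2 \rfloor & \lfloor (n-3)/2 \rfloor & 0
\end{array}\]
For a product of $m$ irreducible root systems, $b$ is the sum of their bounds plus $m-1$.

\subsection{Main theorem}

We replace all of these bounds by $n-1$:

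\begin{maintheorem}[Vanishing]
\label{main:vanish}
Let $\bG$ be a reductive group of semisimple rank $n$ over any field $k$.  For every commutative ring
$\bbF$, we have $\HH_i(\bG(k);\St(\bG;\bbF)) = 0$ for $i < n$.
\end{maintheorem}

This is strictly stronger than the theorem of \cite{MPP} unless every irreducible factor of the
relative root system has rank $1$.

\begin{remark}
An equivalent formulation is that the map
$\HH_j^{\bG(k)}(\Tits(\bG);\bbF) \rightarrow \HH_j(\bG(k);\bbF)$ out of the equivariant homology of the
building is bijective for $j \leq 2n-2$ and surjective for $j = 2n-1$.  The source is computed by a
spectral sequence that only involves the proper parabolic subgroups.
\end{remark}

\begin{remark}
The tensor square of the Steinberg representation plays a central role in our proof, as it does in
\cite{GKRW, MPW, MPP}.  Its coinvariants were determined for $\GL_n$ in \cite{GKRW} and studied for $\SL_n$ in
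\cite{ACKSS}, and Kupers--Rudenko--Sierra \cite{KRS} related its first homology to polylogarithms.
For $\GL_n$ with $\bbF = \Q$, a range of slope $1$ is to be expected from this circle of ideas
(compare the conditional argument over $\Z$ in \cite{CRR}), and we claim no priority for that special case.
Our proof needs no information about these coinvariants.
\end{remark}

\subsection{Sharpness}

Over most fields, there is no group for which Theorem \ref{main:vanish} can be improved:

\begin{maintheorem}[Nonvanishing]
\label{main:sharp}
Let $\bG$ be a reductive group of semisimple rank $n$ over a field $k$ that is not algebraic over a finite
field.  Then $\HH_n(\bG(k);\St(\bG))$ contains an element of infinite order.
\end{maintheorem}

Degree $n$ is also nonzero for split groups over many finite fields; see Remark \ref{remark:finitesharp}.

\subsection{Disjoint apartments}

For infinite fields, the vanishing in Theorem \ref{main:vanish} comes from a shift of degree.
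Define $K(\bG) \subset \St(\bG) \otimes \St(\bG)$ to be the subgroup generated by the tensors
$a \otimes a'$, where $a$ and $a'$ are the classes of two apartments with no vertex in common.  It is
a submodule for the diagonal action of $\bG(k)$.

\begin{maintheorem}[Degree shift]
\label{main:shift}
Let $\bG$ be a reductive group of semisimple rank $n$ over an infinite field $k$.  For all $i \in \Z$, we have
\[\HH_i(\bG(k);\St(\bG)) \cong \HH_{i-n}(\bG(k);K(\bG)).\]
In particular, $\HH_n(\bG(k);\St(\bG))$ is the group of coinvariants $K(\bG)_{\bG(k)}$.
\end{maintheorem}

\begin{example}
For $\bG = \GL_2$, the generators of $K(\bG)$ are the tensors $(x-x') \otimes (y-y')$ with $x,x',y,y'$
distinct points of $\mathbb{P}^1(k)$.  For $\bG = \GL_{n+1}$, they are given by pairs of nondegenerate
simplices in $\mathbb{P}^n$ that share no proper face.  These are the admissible pairs that appear in the theory
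of Aomoto polylogarithms \cite{BGSV}.
\end{example}

\begin{remark}
The hypotheses on $k$ in Theorems \ref{main:sharp} and \ref{main:shift} cannot be dropped.  The building of
$\SL_2$ over $\bbF_2$ consists of three points, so $K(\SL_2) = 0$.  The long exact sequence comparing the symmetric
groups $S_2$ and $S_3 = \SL_2(\bbF_2)$ shows that the Steinberg homology is $0$ in degree $1$ and $\Z/3$ in degree $2$.
\end{remark}

\subsection{Arithmetic groups}

The range in Theorem \ref{main:vanish} is the one that Church--Farb--Putman \cite{CFP} conjectured for
the rational Steinberg homology of $\SL_{n+1}(\Z)$.  Deng \cite{Deng} has recently announced a proof of their
conjecture using automorphic forms, while Br\"{u}ck--Miller--Piterman \cite{BMP} have shown that its analogue is
false for several Euclidean quadratic rings.  Our argument is specific to fields, and we prove
nothing about arithmetic groups.

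\subsection{Outline}

The argument of \cite{MPP} tensors $\St(\bG)$ with the chain complex of the building.  We instead tensor it
with a resolution $\cA_{\bullet}$ of $\Z$ made out of the Steinberg representations $\St_{\sigma}$ of the links of the
simplices $\sigma$.  The result maps to a complex $\cB_{\bullet}$ made out of the $\St_{\sigma} \otimes \St_{\sigma}$.
These complexes are constructed in Part \ref{part:general}.

In Part \ref{part:infinite} we assume that $k$ is infinite and prove two things.  First, a general position argument shows
that $\cB_{\bullet}$ has homology only in degree $n$, where it is $K(\bG)$.  This is the main new point.  Second, the map
$\cA_{\bullet} \otimes \St(\bG) \rightarrow \cB_{\bullet}$ becomes an isomorphism after taking the homology of
$\bG(k)$.  Together these give Theorem \ref{main:shift}.  Part \ref{part:finite} completes the proof of
Theorem \ref{main:vanish} by comparing a finite field with a well-chosen infinite extension, and Part \ref{part:sharp}
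proves Theorem \ref{main:sharp}.

\subsection{Conventions}

Reductive groups are connected.  Algebraic groups are written in boldface, and they and their subgroups are defined
over $k$.  The same letter in italics denotes the group of $k$-points, so $G = \bG(k)$.  All three theorems are
trivial when $n=0$, so we assume that $n \geq 1$.  Unadorned tensor products are over $\Z$.

\part{General theory}
\label{part:general}

In this part $k$ is arbitrary.  We set up our notation for buildings in \S \ref{section:buildings} and
construct the two complexes in \S \ref{section:complexes}.

\section{Buildings and the Steinberg representations of links}
\label{section:buildings}

This section collects standard material.  Our references are \cite{BorelTits} and \cite[\S 20--21]{Borel} for
reductive groups and \cite[Chapter 4]{AB} for buildings.  Write $\Tits = \Tits(\bG)$ and $\St = \St(\bG)$.

\subsection{Simplices and links}

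We identify a simplex of $\Tits$ with its set of vertices, and we count $\emptyset$ as a simplex.  Simplices with
$n$ vertices are \emph{chambers}, and those with $n-1$ vertices are \emph{panels}.  Every vertex has a type in
$\{1,\ldots,n\}$, and a chamber has one vertex of each type.  The group $G$ preserves types and is transitive on the
simplices with a given set of types.

Let $\bP_{\sigma}$ be the parabolic subgroup corresponding to $\sigma$, with $\bP_{\emptyset} = \bG$, and let
$\bU_{\sigma}$ be its unipotent radical.  The stabilizer of $\sigma$ is $P_{\sigma}$.  If $\bL$ is a Levi factor of
$\bP_{\sigma}$, then $\bL$ has semisimple rank $n-|\sigma|$ and the link of $\sigma$ is $\Tits(\bL)$.  We identify
the chambers of this link with the set $\Ch(\sigma)$ of chambers of $\Tits$ containing $\sigma$.  Both $U_{\sigma}$ and
the $k$-points of the center of $\bL$ act trivially on $\Ch(\sigma)$.

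\subsection{Apartments and opposition}
\label{section:opposition}

The apartment of a maximal split torus $\bT$ consists of the simplices $\sigma$ with $\bT \subset \bP_{\sigma}$.  Let
$d$ be the gallery distance between chambers.  Two chambers are \emph{opposite} if their distance is as large as possible.
We will use the following facts.
\begin{enumerate}[(a)]
\item Opposite chambers $C$ and $D$ lie in a unique apartment $\Sigma(C,D)$.  A simplex $\sigma$ of the apartment of $\bT$ is
opposite to exactly one simplex $\sigma^-$ of that apartment, and $\bP_{\sigma} \cap \bP_{\sigma^-}$ is the Levi
factor of $\bP_{\sigma}$ containing $\bT$.
\item The chambers are the $k$-points of an irreducible variety $\bX$, the quotient of $\bG$ by a minimal parabolic subgroup.
If $C$ and $D$ are opposite, then $u \mapsto uD$ is an open immersion $\bU_C \rightarrow \bX$ that takes $U_C$
bijectively to the set of chambers opposite $C$.  As a $k$-variety, $\bU_C$ is an affine space.
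\item For a simplex $\sigma$ and a chamber $D$, there is a chamber $D_{\sigma} \in \Ch(\sigma)$, the
\emph{projection} of $D$, such that $d(D,E) = d(D,D_{\sigma}) + d(D_{\sigma},E)$ for all $E \in \Ch(\sigma)$.  It
lies in every apartment containing $D$ and $\sigma$.
\end{enumerate}

\subsection{Steinberg representations of links}

For a simplex $\sigma$, let $\St_{\sigma}$ be the group of finitely supported functions
$x\colon \Ch(\sigma) \rightarrow \Z$ such that
\[\sum_{C \in \Ch(\pi)} x(C) = 0 \quad \text{for every panel $\pi \supset \sigma$}.\]
When simplices are oriented by the order of their types, these are the top-dimensional cycles in the link of $\sigma$.  Thus
$\St_{\sigma}$ is a free abelian group with an action of $P_{\sigma}$.  We have $\St_{\emptyset} = \St$, and
$\St_C = \Z$ for a chamber $C$.  For $\sigma \subset \tau$, restricting functions gives a map
\[r_{\tau}\colon \St_{\sigma} \longrightarrow \St_{\tau}.\]

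For opposite chambers $C$ and $D$, let $\bbA(C,D) \in \St$ be the class of $\Sigma(C,D)$ that takes the value $1$ at $C$.
Its value at a chamber $E$ is $(-1)^{d(C,E)}$ if $E$ lies in $\Sigma(C,D)$, and is $0$ otherwise.

\begin{theorem}[{Solomon--Tits, \cite[Theorem 4.73]{AB}}]
\label{theorem:solomontits}
The reduced homology of $\Tits$ is concentrated in degree $n-1$.  For a fixed chamber $D$, the classes $\bbA(C,D)$ with $C$
opposite $D$ form a basis of $\St$.
\end{theorem}

The same holds for every link.  Since $C$ is the only chamber of $\Sigma(C,D)$ that is opposite $D$, the expansion of $x \in \St$ in
this basis is
\begin{equation}
\label{eqn:expansion}
x = \sum_{\text{$C$ opposite $D$}} x(C)\, \bbA(C,D).
\end{equation}
Here is a version of this for links:

\begin{lemma}
\label{lemma:expansion}
Let $\sigma$ be a simplex, let $x \in \St_{\sigma}$, and let $D$ be a chamber that is opposite to every chamber in the
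support of $x$.  Then $x = \sum_C x(C)\, r_{\sigma}(\bbA(C,D))$, where $C$ ranges over the support of $x$.
\end{lemma}
\begin{proof}
Let $C$ be in the support of $x$.  It maximizes the distance from $D$, so by \S \ref{section:opposition}(c) it maximizes the
distance from $D_{\sigma}$ within $\Ch(\sigma)$.  In other words, $C$ and $D_{\sigma}$ are opposite in the link of $\sigma$.
The link of $\sigma$ in $\Sigma(C,D)$ is an apartment containing both of them, and $r_{\sigma}(\bbA(C,D))$ is the class of this apartment that takes the
value $1$ at $C$.  The lemma is therefore \eqref{eqn:expansion} for the link of $\sigma$ and its chamber $D_{\sigma}$.
\end{proof}

\subsection{Reeder's theorem}

The next lemma is due to Reeder \cite[Proposition 1.1]{Reeder}.  We include a proof because we need to know how his
isomorphism interacts with $r_{\sigma}$.

\begin{lemma}
\label{lemma:reeder}
Let $\sigma$ be a simplex and let $\bL$ be a Levi factor of $\bP_{\sigma}$.  There is an $L$-equivariant map
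$s\colon \St_{\sigma} \rightarrow \St$ such that $r_{\sigma} \circ s = \id$ and such that the induced map
$\Ind_L^{P_{\sigma}} \St_{\sigma} \rightarrow \St$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the apartment of a maximal split torus of $\bL$.  Choose a chamber $D \supset \sigma$ of $\Sigma$, and let $C$ and
$\sigma^- \subset C$ be the opposites of $D$ and $\sigma$ in $\Sigma$.  Set $a = \bbA(C,D)$ and $N = U_D \cap L$, so
$U_D = U_{\sigma} \rtimes N$.  By Theorem \ref{theorem:solomontits} and \S \ref{section:opposition}(b), the elements
$ua = \bbA(uC,D)$ with $u \in U_D$ form a basis of $\St$.  Likewise, the elements $u\, r_{\sigma}(a)$ with $u \in N$ form a
basis of $\St_{\sigma}$.  Let $S \subset \St$ be the span of $Na$.  Then $r_{\sigma}$ maps $S$ isomorphically
onto $\St_{\sigma}$, and $\St = \bigoplus_{u \in U_{\sigma}} uS$.  We can take $s$ to be the inverse of $r_{\sigma}|_S$ once we know that $L$
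preserves $S$.

For this, it suffices to check that $ga \in S$ for $g \in L$.  The apartment $g\Sigma$ contains $\sigma$ and $\sigma^-$.  If $ua$
occurs in the expansion of $ga$, then by \eqref{eqn:expansion} the chamber $uC$ lies in $g\Sigma$.  Its face $u\sigma^-$ is
opposite $u\sigma = \sigma$, so $u\sigma^- = \sigma^-$.  Hence $u \in U_D \cap P_{\sigma^-} = N$.
\end{proof}

\section{Two complexes}
\label{section:complexes}

We now assemble the groups $\St_{\sigma}$ and their tensor squares into chain complexes.  If $v \notin \sigma$ and
$\sigma \cup v$ is a simplex, let $\epsilon(\sigma,v) = (-1)^j$, where $j$ is the number of vertices of $\sigma$ whose type is
smaller than that of $v$.  These signs are $G$-invariant.

\subsection{A resolution of the trivial representation}

For $0 \leq p \leq n$, set
\[\cA_p = \bigoplus_{|\sigma| = n-p} \St_{\sigma}.\]
Define $\delta\colon \cA_p \rightarrow \cA_{p-1}$ on $x \in \St_{\sigma}$ by
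$\delta x = \sum_v \epsilon(\sigma,v)\, r_{\sigma \cup v}(x)$, where $v$ ranges over the vertices of the link of $\sigma$.
The sum is finite because $x$ has finite support.  We obtain a chain complex of $G$-modules that are free as abelian groups.

The following is an instance of Zeeman's duality for local homology \cite{Zeeman}.  For finite $k$, complexes of this shape also underlie
the duality of Deligne--Lusztig \cite{DL}.

\begin{lemma}
\label{lemma:resolution}
The complex $\cA_{\bullet}$ is a resolution of the trivial $G$-module $\Z$.
\end{lemma}
\begin{proof}
Consider the free abelian group on the pairs of simplices $(\sigma,\tau)$ with $\sigma \subset \tau$.  It carries commuting
$G$-equivariant differentials
\[\delta(\sigma,\tau) = \sum_{v \in \tau \setminus \sigma} \epsilon(\sigma,v)\, (\sigma \cup v,\tau) \quad \text{and} \quad
\partial(\sigma,\tau) = \sum_{v \in \tau \setminus \sigma} \epsilon(\tau \setminus v,v)\, (\sigma,\tau \setminus v).\]
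This is a bounded double complex in which $(\sigma,\tau)$ has total degree $|\tau|-|\sigma|$.  We compute its total homology in two ways.

For fixed $\tau$, the $\delta$-complex is the augmented cochain complex of the simplex $\tau$, which is acyclic unless
$\tau = \emptyset$.  The total homology is therefore the trivial module $\Z$ in degree $0$.  For fixed $\sigma$, the $\partial$-complex
is a shift of the augmented chain complex of the link of $\sigma$.  By Theorem \ref{theorem:solomontits}, its homology is
$\St_{\sigma}$, located where $|\tau| = n$.  The total homology is therefore also the homology of $\cA_{\bullet}$.
\end{proof}

\subsection{The diagonal complex}

For $\sigma \subset \tau$, write
\[\rho_{\tau} = r_{\tau} \otimes r_{\tau}\colon \St_{\sigma} \otimes \St_{\sigma} \longrightarrow \St_{\tau} \otimes \St_{\tau}.\]
For $0 \leq p \leq n$, set
\[\cB_p = \bigoplus_{|\sigma| = n-p} \St_{\sigma} \otimes \St_{\sigma}.\]
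The differential on $z \in \St_{\sigma} \otimes \St_{\sigma}$ is
$\delta z = \sum_v \epsilon(\sigma,v)\, \rho_{\sigma \cup v}(z)$.  The maps
$\id \otimes r_{\sigma}\colon \St_{\sigma} \otimes \St \rightarrow \St_{\sigma} \otimes \St_{\sigma}$ fit together into a
$G$-equivariant chain map
\begin{equation}
\label{eqn:comparison}
\Psi\colon \cA_{\bullet} \otimes \St \longrightarrow \cB_{\bullet}.
\end{equation}

We view elements of $\St_{\sigma} \otimes \St_{\sigma}$ as finitely supported functions on $\Ch(\sigma) \times \Ch(\sigma)$, so that
$\rho_{\tau}$ is again restriction.  Define
\begin{align*}
K_{\sigma} &= \{z \in \St_{\sigma} \otimes \St_{\sigma} \mid \text{$\rho_{\tau}(z) = 0$ for all $\tau \supsetneq \sigma$}\} \\
           &= \{z \in \St_{\sigma} \otimes \St_{\sigma} \mid \text{$z(C,C') = 0$ whenever $C \cap C' \neq \sigma$}\}.
\end{align*}
In particular, $\HH_n(\cB_{\bullet}) = K_{\emptyset}$.

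\begin{example}
When $n=1$, the building is a set.  The group $\cB_1$ consists of the finitely supported integer matrices indexed by this set whose rows and
columns sum to zero.  The differential $\cB_1 \rightarrow \cB_0$ extracts the diagonal.  It is surjective because there
are at least three points: for distinct $x,y,y'$ it takes $(x-y) \otimes (x-y')$ to $\pm x$.
\end{example}

\part{Infinite fields (Theorem \ref{main:shift})}
\label{part:infinite}

Throughout this part, $k$ is infinite.  We put apartments in general position in \S \ref{section:generic} and use this
to compute the homology of $\cB_{\bullet}$ in \S \ref{section:exactness}.  We then analyze the map $\Psi$ in
\S \ref{section:unipotent} and deduce Theorem \ref{main:shift} in \S \ref{section:proofshift}.

\section{Apartments in general position}
\label{section:generic}

The goal of this section is to extend an element of $K_{\sigma}$ to an element of $\St \otimes \St$ that is invisible
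at every vertex outside $\sigma$.

\subsection{Generic chambers}

We first choose many apartments at once so that they avoid a given finite set.  A related statement for a single
apartment of $\GL_n$ appears in \cite[\S 2]{GKRW}.

\begin{lemma}
\label{lemma:generic}
Let $\cC$ be a finite set of chambers and let $Y$ be a finite set of vertices.  There is a chamber $D$ such that for every $C \in \cC$:
\begin{itemize}
\item $D$ is opposite $C$; and
\item every vertex of $Y$ that lies in $\Sigma(C,D)$ lies in $C$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $C \in \cC$.  Choose an apartment $\Sigma$ containing $C$, with maximal split torus $\bT$, and let $C^-$ be the chamber of $\Sigma$
opposite $C$.  The chambers opposite $C$ are the $uC^-$ with $u \in U_C$, and $\Sigma(C,uC^-) = u\Sigma$.  As $u$ fixes the
vertices of $C$, the second condition holds for $D = uC^-$ provided that $uv \neq y$ for all $y \in Y$ and all vertices $v$ of $\Sigma$
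outside $C$.

There are finitely many such pairs $(v,y)$.  For each one, the set of $u$ with $uv = y$ is either empty or a coset of
$U_C \cap P_v$.  The group $\bP_v$ contains the centralizer $Z_{\bG}(\bT)$, and it does not contain
$\bP_C = \bU_C \rtimes Z_{\bG}(\bT)$ because $v \notin C$.  So $\bU_C \cap \bP_v$ is a proper closed subgroup of the smooth
connected group $\bU_C$.  By \S \ref{section:opposition}(b), it follows that there is a nonempty open subset $\bX_C \subset \bX$
all of whose $k$-points satisfy both conditions for $C$.

Since $\bX$ is irreducible, $\bigcap_{C \in \cC} \bX_C$ is nonempty and open.  It has a $k$-point because $k$ is infinite and $\bX$ has an
open subset isomorphic to an affine space.
\end{proof}

\subsection{Lifting from links}

Applying Lemma \ref{lemma:generic} twice gives the extension we want:

\begin{proposition}
\label{proposition:lift}
Let $\sigma$ be a simplex and let $z \in K_{\sigma}$.  There exists $\tilde{z} \in \St \otimes \St$ such that:
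\begin{enumerate}[(i)]
\item $\rho_{\sigma}(\tilde{z}) = z$;
\item $\tilde{z}$ is an integer combination of tensors $a \otimes a'$, where $a$ and $a'$ are the classes of apartments whose common vertices are
exactly the vertices of $\sigma$; and
\item $\rho_{\tau}(\tilde{z}) = 0$ for every simplex $\tau \not\subset \sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $z = \sum_j x_j \otimes x'_j$ with $x_j,x'_j \in \St_{\sigma}$, and let $\cC \subset \Ch(\sigma)$ be the union of the
supports of the $x_j$ and $x'_j$.  Make the following choices in order.
\begin{itemize}
\item Let $Y$ be the set of vertices of the chambers in $\cC$, and let $D$ be given by Lemma \ref{lemma:generic} for $\cC$ and $Y$.
\item Let $Y'$ be the set of vertices of the apartments $\Sigma(C,D)$ with $C \in \cC$, and let $D'$ be given by
Lemma \ref{lemma:generic} for $\cC$ and $Y'$.
\end{itemize}
Define
\[\tilde{z} = \sum_{C,C' \in \cC} z(C,C')\, \bbA(C,D) \otimes \bbA(C',D').\]
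Since $z(C,C') = \sum_j x_j(C) x'_j(C')$, Lemma \ref{lemma:expansion} gives
\[\rho_{\sigma}(\tilde{z}) = \sum_j \Big(\sum_{C} x_j(C)\, r_{\sigma}(\bbA(C,D))\Big) \otimes \Big(\sum_{C'} x'_j(C')\, r_{\sigma}(\bbA(C',D'))\Big) = \sum_j x_j \otimes x'_j.\]
This proves (i).

For (ii), let $C,C' \in \cC$ and let $v$ be a common vertex of $\Sigma(C,D)$ and $\Sigma(C',D')$.  Then $v \in Y'$, so $v \in C'$ by the choice of $D'$.
Hence $v \in Y$, so $v \in C$ by the choice of $D$.  The common vertices of these two apartments are thus exactly those of
$C \cap C'$.  Because $z \in K_{\sigma}$, we have $C \cap C' = \sigma$ whenever $z(C,C') \neq 0$.

Finally, (iii) follows from (ii).  Indeed, if $\tau \not\subset \sigma$, then in each term $a \otimes a'$ one of the two apartments does not contain $\tau$,
and $r_{\tau}$ kills its class.
\end{proof}

\begin{corollary}
\label{corollary:generators}
We have $K_{\emptyset} = K(\bG)$.
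\end{corollary}
\begin{proof}
The generators of $K(\bG)$ clearly lie in $K_{\emptyset}$.  The reverse inclusion is the case $\sigma = \emptyset$ of
Proposition \ref{proposition:lift}, since $\rho_{\emptyset} = \id$.
\end{proof}

\section{Exactness of the diagonal complex}
\label{section:exactness}

Proposition \ref{proposition:lift} lets us split $\cB_{\bullet}$, non-equivariantly, into a sum of cochain complexes of simplices.
This yields:

\begin{proposition}
\label{proposition:exact}
There is an exact sequence of $G$-modules
\[0 \longrightarrow K(\bG) \longrightarrow \cB_n \longrightarrow \cB_{n-1} \longrightarrow \cdots \longrightarrow \cB_0 \longrightarrow 0.\]
\end{proposition}
\begin{proof}
By Corollary \ref{corollary:generators}, we only have to show that $\HH_p(\cB_{\bullet}) = 0$ for $p<n$.  Each $K_{\sigma}$ is a subgroup of a free
abelian group and is thus free.  Applying Proposition \ref{proposition:lift} to a basis, we get homomorphisms
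$h_{\sigma}\colon K_{\sigma} \rightarrow \St \otimes \St$ with
\begin{equation}
\label{eqn:h}
\rho_{\sigma} \circ h_{\sigma} = \id \quad \text{and} \quad \rho_{\tau} \circ h_{\sigma} = 0 \text{ for $\tau \not\subset \sigma$}.
\end{equation}
For each simplex $\tau$, define
\[\Phi_{\tau}\colon \bigoplus_{\sigma \supset \tau} K_{\sigma} \longrightarrow \St_{\tau} \otimes \St_{\tau}, \qquad
(z_{\sigma}) \longmapsto \sum_{\sigma} \rho_{\tau}(h_{\sigma}(z_{\sigma})).\]
The proof now has three steps.

\begin{step}{1}
The map $\Phi_{\tau}$ is injective.
\end{step}

Given a nonzero element $(z_{\sigma})$, choose $\sigma_0$ maximal with $z_{\sigma_0} \neq 0$.  By \eqref{eqn:h}, applying $\rho_{\sigma_0}$ to its image
gives $z_{\sigma_0}$.

\begin{step}{2}
The map $\Phi_{\tau}$ is surjective.
\end{step}

For $x \in \St_{\tau} \otimes \St_{\tau}$, let $S(x)$ be the set of simplices $\sigma \supset \tau$ with $\rho_{\sigma}(x) \neq 0$.  This set is finite, and
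if it contains $\sigma$ then it contains every simplex between $\tau$ and $\sigma$.  We show by induction on $|S(x)|$ that $x$ is in the image.
If $S(x)$ is empty, then $x=0$.  Otherwise, choose a maximal $\sigma \in S(x)$.  Then $z = \rho_{\sigma}(x)$ lies in $K_{\sigma}$, and we set
$x' = x - \rho_{\tau}(h_{\sigma}(z))$.  By \eqref{eqn:h}, we have $\rho_{\sigma}(x') = 0$, and $\rho_{\sigma'}(x') = \rho_{\sigma'}(x)$ for all
$\sigma' \supset \tau$ not contained in $\sigma$.  So $S(x') \subsetneq S(x)$, and the inductive hypothesis applies to $x'$.

\begin{step}{3}
We have $\HH_p(\cB_{\bullet}) = 0$ for $p<n$.
\end{step}

Let $\cE_{\bullet}(\sigma)$ be the chain complex with one basis element $[\tau]$ of degree $n-|\tau|$ for each $\tau \subset \sigma$, and with differential
\[\delta[\tau] = \sum_{v \in \sigma \setminus \tau} \epsilon(\tau,v)\, [\tau \cup v].\]
This is the augmented cochain complex of the simplex $\sigma$.  It is acyclic for $\sigma \neq \emptyset$, and is $\Z$ in degree $n$ for $\sigma = \emptyset$.  Consider the map
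\[\bigoplus_{\sigma} K_{\sigma} \otimes \cE_{\bullet}(\sigma) \longrightarrow \cB_{\bullet}, \qquad z \otimes [\tau] \longmapsto \rho_{\tau}(h_{\sigma}(z)) \in \St_{\tau} \otimes \St_{\tau}.\]
It is a chain map since $\rho_{\tau \cup v} \circ h_{\sigma} = 0$ for $v \notin \sigma$, and it is bijective by Steps 1 and 2.  The homology of its source is
concentrated in degree $n$.
\end{proof}

\section{Removing unipotent radicals}
\label{section:unipotent}

This section shows that the map $\Psi$ from \eqref{eqn:comparison} is a homology isomorphism in each degree.

\subsection{Parabolic subgroups and their Levi factors}

Let $\bP = \bU \rtimes \bL$ be a Levi decomposition of a parabolic subgroup.  Choose a central cocharacter
$\lambda\colon \GL_1 \rightarrow \bL$ all of whose weights on the Lie algebra of $\bU$ are positive.  By
\cite[Exp.~XXVI, Proposition 2.1]{SGA3}, the group $\bU$ has a finite central series, stable under $\bL$, whose quotients are vector groups with linear
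$\bL$-actions.  Splitting these into weight spaces and taking $k$-points, we get:
\begin{equation}
\tag{$\ast$}\label{eqn:series}
\parbox{0.85\textwidth}{The group $U$ has a finite central series, stable under conjugation by $\lambda(k^{\times})$, each of whose quotients is a
$k$-vector space on which $\lambda(t)$ acts as the scalar $t^m$ for some $m \geq 1$.}
\end{equation}
The next lemma is a form of the ``center kills'' argument of Nesterenko--Suslin \cite{NS}.  The group ring element in its proof is taken from
that work and from Schlichting \cite{Schlichting}.

\begin{lemma}
\label{lemma:centerkills}
Let $E$ be a $P$-module that is free as an abelian group and on which $U$ and $\lambda(k^{\times})$ act trivially.  Then
$\HH_{\ast}(L;E) \rightarrow \HH_{\ast}(P;E)$ is an isomorphism.
\end{lemma}
\begin{proof}
This map is induced by a map between complexes of free abelian groups.  It is therefore enough to prove the lemma with $E$ replaced by
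$E \otimes F$ for each prime field $F$.  Call an $F[k^{\times}]$-module \emph{negligible} if it is annihilated by an element of $\Z[k^{\times}]$ of augmentation $1$.
Subquotients and extensions of negligible modules are negligible.

\begin{step}{1}
Assume that $F$ is the prime field of $k$.  Let $V_1,\ldots,V_j$ be $k$-vector spaces with $j \geq 1$, and let $t \in k^{\times}$ act on $V_i$ by $t^{m_i}$ with $m_i \geq 1$.
Then $V_1 \otimes_F \cdots \otimes_F V_j$ is negligible.
\end{step}

Set $m = m_1 + \cdots + m_j$.  Define $\mu\colon k^m \rightarrow \End_F(V_1 \otimes_F \cdots \otimes_F V_j)$ by letting the product of the first $m_1$ coordinates act on $V_1$,
the product of the next $m_2$ act on $V_2$, and so on.  The map $\mu$ is additive in each variable, and $t$ acts as $\mu(t,\ldots,t)$.  Since $k$ is infinite,
we can choose $x_0,\ldots,x_m \in k$ such that $x_I = \sum_{i \in I} x_i$ is nonzero for every nonempty $I \subset \{0,\ldots,m\}$.  The element
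\[e = -\sum_{I \neq \emptyset} (-1)^{|I|}\, [x_I] \in \Z[k^{\times}]\]
has augmentation $1$.  It acts as
\[-\sum_{I \neq \emptyset} (-1)^{|I|} \mu(x_I,\ldots,x_I) = -\sum_{i_1,\ldots,i_m} \Big(\sum_{I \supset \{i_1,\ldots,i_m\}} (-1)^{|I|}\Big) \mu(x_{i_1},\ldots,x_{i_m}).\]
Every inner sum is $0$, because $\{i_1,\ldots,i_m\}$ is a proper subset of $\{0,\ldots,m\}$.

\begin{step}{2}
For $q>0$, the module $\HH_q(U;F)$ is negligible.
\end{step}

If $F$ is not the prime field of $k$, then $k$-vector spaces are $F$-acyclic, and hence so is $U$.  Assume that $F$ is the prime field of $k$.  For an
$F$-vector space $V$, the homology $\HH_{\ast}(V;F)$ is naturally the exterior algebra on $V$ in characteristic $0$, the divided power algebra in characteristic $2$, and
the tensor product of the two in odd characteristic \cite[\S V.6]{Brown}.\footnote{In characteristic $2$, naturality follows by dualizing
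$\HH^{\ast}(V;F) = \operatorname{Sym}(V^{\ast})$ for finite $V$ and passing to direct limits.}  For $q>0$, it follows that $\HH_q(V;F)$ is naturally a finite direct sum of
subquotients of positive tensor powers of $V$.

For a central extension $1 \rightarrow V \rightarrow U' \rightarrow U'' \rightarrow 1$, the Hochschild--Serre spectral sequence has
$\mathrm{E}^2_{ab} = \HH_a(U'';F) \otimes_F \HH_b(V;F)$.  By induction along the series \eqref{eqn:series}, we find that for $q>0$ the module $\HH_q(U;F)$ has a
finite filtration whose quotients are subquotients of modules as in Step 1.  It is therefore negligible.

\begin{step}{3}
The map $\HH_{\ast}(L;E \otimes F) \rightarrow \HH_{\ast}(P;E \otimes F)$ is an isomorphism.
\end{step}

The Hochschild--Serre spectral sequence of $P \rightarrow L$ has $\mathrm{E}^2_{pq} = \HH_p(L;\HH_q(U;F) \otimes E)$.  Fix $q>0$, and let $e \in \Z[k^{\times}]$ be an element of
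augmentation $1$ that annihilates $\HH_q(U;F)$.  As $\lambda(k^{\times})$ acts trivially on $E$, the element $e$ annihilates $\HH_q(U;F) \otimes E$.  On the other hand,
a central element of $L$ acting on a coefficient module induces the identity on homology \cite[Proposition III.8.1]{Brown}, so $e$ induces the identity on
$\mathrm{E}^2_{pq}$.  Hence $\mathrm{E}^2_{pq} = 0$ for $q>0$.  The projection $P \rightarrow L$ thus induces an isomorphism, and so does its section $L \rightarrow P$.
\end{proof}

\subsection{Comparing the two complexes}

We now combine this with Reeder's theorem:

\begin{proposition}
\label{proposition:compare}
For $0 \leq p \leq n$, the map $\Psi$ induces an isomorphism $\HH_{\ast}(G;\cA_p \otimes \St) \rightarrow \HH_{\ast}(G;\cB_p)$.
\end{proposition}
\begin{proof}
By Shapiro's lemma, the map in question is the direct sum of the maps
\begin{equation}
\label{eqn:local}
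(\id \otimes r_{\sigma})_{\ast}\colon \HH_{\ast}(P_{\sigma};\St_{\sigma} \otimes \St) \longrightarrow \HH_{\ast}(P_{\sigma};\St_{\sigma} \otimes \St_{\sigma}),
\end{equation}
where $\sigma$ ranges over representatives for the orbits of simplices with $n-p$ vertices.  Let $\bL$ and $s$ be as in Lemma \ref{lemma:reeder}.
That lemma implies that $\id \otimes s$ induces an isomorphism $\Ind_L^{P_{\sigma}}(\St_{\sigma} \otimes \St_{\sigma}) \cong \St_{\sigma} \otimes \St$.
Using Shapiro's lemma again, we see that
\[(\id \otimes s)_{\ast}\colon \HH_{\ast}(L;\St_{\sigma} \otimes \St_{\sigma}) \longrightarrow \HH_{\ast}(P_{\sigma};\St_{\sigma} \otimes \St)\]
is an isomorphism.  Since $r_{\sigma} \circ s = \id$, its composition with \eqref{eqn:local} is the map induced by the inclusion $L \hookrightarrow P_{\sigma}$ with coefficients in
$\St_{\sigma} \otimes \St_{\sigma}$.  Both $U_{\sigma}$ and $\lambda(k^{\times})$ act trivially on these coefficients, so this composition is an isomorphism by
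Lemma \ref{lemma:centerkills}.  We conclude that \eqref{eqn:local} is an isomorphism.
\end{proof}

\section{Proof of the degree shift}
\label{section:proofshift}

We now have everything needed for:

\begin{restateshift}
Let $\bG$ be a reductive group of semisimple rank $n$ over an infinite field $k$.  For all $i \in \Z$, we have
$\HH_i(\bG(k);\St(\bG)) \cong \HH_{i-n}(\bG(k);K(\bG))$.
\end{restateshift}
\begin{proof}
We use the homology of $G$ with coefficients in a chain complex \cite[\S VII.5]{Brown}.  This is unchanged by quasi-isomorphisms, and also by chain maps that induce
an isomorphism on $\HH_{\ast}(G;-)$ in each degree.  Since $\St$ is free abelian, Lemma \ref{lemma:resolution} shows that $\cA_{\bullet} \otimes \St$ is a resolution of $\St$.
By Proposition \ref{proposition:exact}, the complex $\cB_{\bullet}$ is quasi-isomorphic to $K(\bG)$ placed in degree $n$.  Together with
Proposition \ref{proposition:compare}, this gives
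\[\HH_i(G;\St) \cong \HH_i(G;\cA_{\bullet} \otimes \St) \cong \HH_i(G;\cB_{\bullet}) \cong \HH_{i-n}(G;K(\bG)).\qedhere\]
\end{proof}

\begin{corollary}
\label{corollary:infinite}
Theorem \textnormal{\ref{main:vanish}} holds when $k$ is infinite.
\end{corollary}
\begin{proof}
Group homology is zero in negative degrees, so $\HH_i(G;\St) = 0$ for $i<n$.  As $\St$ is free abelian and $\St(\bG;\bbF) = \St \otimes \bbF$, the universal coefficient
theorem gives the same range for all $\bbF$.
\end{proof}

\part{Finite fields (Theorem \ref{main:vanish})}
\label{part:finite}

General position is not available over a finite field.  In \S \ref{section:enlarge} we show that such a field can be enlarged without changing
Steinberg homology modulo a given prime.  We finish the proof of Theorem \ref{main:vanish} in \S \ref{section:proofvanish}.

\section{Enlarging a finite field}
\label{section:enlarge}

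In this section $k = \bbF_q$ has characteristic $p$.  Much more general comparisons between groups of Lie type over different finite fields were proved by
Broto--M{\o}ller--Oliver \cite{BMO}.  The case we need has a short direct proof.

\subsection{Coprime automorphisms}

We start with a standard consequence of coprime action (cf.\ Glauberman \cite{Glauberman}).

\begin{lemma}
\label{lemma:coprime}
Let $\Gamma$ be a finite group, let $r$ be a prime not dividing $|\Gamma|$, and let $\phi$ be an automorphism of $\Gamma$ with $\phi^r = \id$.  Let $\Gamma_0$ be the
subgroup fixed by $\phi$.  If the prime $\ell$ does not divide $[\Gamma:\Gamma_0]$, then $\HH_{\ast}(\Gamma_0;\bbF_{\ell}) \rightarrow \HH_{\ast}(\Gamma;\bbF_{\ell})$ is an isomorphism.
\end{lemma}
\begin{proof}
We prove the dual statement in cohomology.  Restriction followed by corestriction is multiplication by $[\Gamma:\Gamma_0]$, so it is enough to show that the same is true
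in the other order.

For $g \in \Gamma$, set $Q_g = \Gamma_0 \cap g\Gamma_0 g^{-1}$ and define $c_g\colon Q_g \rightarrow \Gamma_0$ by $c_g(x) = g^{-1}xg$.  Consider the set of
$h \in \Gamma$ such that $h^{-1}xh = c_g(x)$ for all $x \in Q_g$.  It is a coset of the centralizer of $Q_g$, so its size is prime to $r$.  It is preserved by $\phi$, since
$\phi$ fixes both $x$ and $c_g(x)$.  It therefore contains an element of $\Gamma_0$.  As inner automorphisms of $\Gamma_0$ act trivially on cohomology, $c_g^{\ast}$ is the
restriction map from $\Gamma_0$ to $Q_g$.  For $z \in \HH^{\ast}(\Gamma_0;\bbF_{\ell})$, the double coset formula \cite[Proposition III.9.5]{Brown} now gives
\[\res^{\Gamma}_{\Gamma_0} \cores^{\Gamma}_{\Gamma_0}(z) = \sum_{g \in \Gamma_0 \backslash \Gamma / \Gamma_0} \cores^{\Gamma_0}_{Q_g}(c_g^{\ast} z)
= \sum_{g \in \Gamma_0 \backslash \Gamma / \Gamma_0} [\Gamma_0:Q_g]\, z = [\Gamma:\Gamma_0]\, z.\qedhere\]
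\end{proof}

\subsection{Orders of parabolic subgroups}
\label{section:orders}

By Lang's theorem, $\bG$ has a Borel subgroup $\bB$.  Let $\bU$ be its unipotent radical and let $\bM \subset \bB$ be a maximal torus.  The Frobenius element acts on the
geometric character lattice of $\bM$ by an automorphism $\theta$ of some finite order $e$ that permutes the absolute simple roots.  The parabolic subgroups
$\bP_J \supset \bB$ are indexed by the sets $J$ of $\theta$-orbits of simple roots, and there are $n$ such orbits.  The relative Weyl group $W$ is the subgroup of the absolute
Weyl group fixed by $\theta$.  Let $W_J \subset W$ be the subgroup corresponding to $J$.

Let $k_r$ be the extension of $k$ of degree $r$.  If $r \equiv 1 \pmod{e}$, then $\theta^r = \theta$.  Passing from $k$ to $k_r$ then does not change
the semisimple rank, the list of groups $\bP_J$, or the groups $W_J$.  For such $r$, the Bruhat decomposition and the formula for the order of a torus
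\cite[\S 2.9 and Proposition 3.3.5]{Carter} give
\begin{equation}
\label{eqn:order}
|\bP_J(k_r)| = f_J(q^r), \quad \text{where} \quad f_J(x) = x^{\dim \bU} \det(x - \theta) \sum_{w \in W_J} x^{\dim (\bB w \bB/\bB)} \in \Z[x].
\end{equation}
The polynomial $f_J$ does not depend on $r$.  Taking $r=1$ and $\bP_J = \bG$, we also see that $U$ is a Sylow $p$-subgroup of $G$.

\subsection{Extensions that preserve Steinberg homology}

For a field extension $k'/k$, write $\bG_{k'}$ for the base change of $\bG$.

\begin{proposition}
\label{proposition:enlarge}
Let $\ell \neq p$ be a prime.  There is a finite extension $k' \supsetneq k$ such that $\bG_{k'}$ has semisimple rank $n$ and the inclusion of buildings induces an isomorphism
\[\HH_{\ast}(\bG(k);\St(\bG;\bbF_{\ell})) \longrightarrow \HH_{\ast}(\bG(k');\St(\bG_{k'};\bbF_{\ell})).\]
\end{proposition}
\begin{proof}
Choose $m$ with $\ell^m > |G|$.  By Dirichlet's theorem, there is a prime $r > |G|$ with $r \equiv 1$ modulo $e\,\ell^{m-1}(\ell-1)$.  Set $k' = k_r$.  We have
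$q^r \equiv q$ both modulo $r$ and modulo $\ell^m$, so for every $J$
\[f_J(q^r) \equiv f_J(q) \pmod{r} \quad \text{and} \quad f_J(q^r) \equiv f_J(q) \pmod{\ell^m}.\]
Since $0 < f_J(q) \leq |G|$, it follows from \eqref{eqn:order} that $r$ does not divide $|\bP_J(k')|$ and that $\ell$ does not divide $[\bP_J(k'):\bP_J(k)]$.
Lemma \ref{lemma:coprime}, applied to the Frobenius automorphism of $\bP_J(k')$, shows that
\begin{equation}
\label{eqn:parabolics}
\HH_{\ast}(\bP_J(k);\bbF_{\ell}) \longrightarrow \HH_{\ast}(\bP_J(k');\bbF_{\ell})
\end{equation}
is an isomorphism for every $J$.  This includes the case $\bP_J = \bG$.

The augmented chain complex of $\Tits(\bG)$ with coefficients in $\bbF_{\ell}$ is the direct sum of the permutation modules $\bbF_{\ell}[\bG(k)/\bP_J(k)]$, with the summand
indexed by $J$ in degree $n-1-|J|$.  It is quasi-isomorphic to $\St(\bG;\bbF_{\ell})$ placed in degree $n-1$.  The same is true over $k'$.  By Shapiro's lemma and
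\eqref{eqn:parabolics}, the inclusion of chain complexes induces an isomorphism on the first pages of the spectral sequences computing group homology with coefficients
in these complexes.  The proposition follows.
\end{proof}

\section{Proof of the vanishing theorem}
\label{section:proofvanish}

We can now prove our main theorem:

\begin{restatevanish}
Let $\bG$ be a reductive group of semisimple rank $n$ over any field $k$.  For every commutative ring
$\bbF$, we have $\HH_i(\bG(k);\St(\bG;\bbF)) = 0$ for $i < n$.
\end{restatevanish}
\begin{proof}
By Corollary \ref{corollary:infinite}, we may assume that $k$ is finite, say of characteristic $p$.  By universal coefficients, it is enough to treat $\bbF = \Z$.
The group $\HH_i(G;\St)$ is finitely generated, and for each prime $\ell$ its reduction modulo $\ell$ injects into $\HH_i(G;\St(\bG;\bbF_{\ell}))$.  So it is enough to
show that the latter is zero for $i<n$.  There are two cases.

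\begin{case}{1}
The prime $\ell$ is different from $p$.
\end{case}

Applying Proposition \ref{proposition:enlarge} repeatedly, we get a strictly increasing tower of finite fields $k = k^{(0)} \subset k^{(1)} \subset \cdots$ along which neither the
semisimple rank nor the mod-$\ell$ Steinberg homology changes.  Let $k^{(\infty)}$ be its union.  Every parabolic subgroup of $\bG_{k^{(\infty)}}$ is defined over some $k^{(j)}$,
so the building over $k^{(\infty)}$ is the union of the buildings over the $k^{(j)}$.  In particular, $\bG_{k^{(\infty)}}$ has semisimple rank $n$.  Since homology commutes with
direct limits,
\[\HH_i(\bG(k);\St(\bG;\bbF_{\ell})) \cong \HH_i(\bG(k^{(\infty)});\St(\bG_{k^{(\infty)}};\bbF_{\ell})).\]
The field $k^{(\infty)}$ is infinite, so the right side is zero for $i<n$ by Corollary \ref{corollary:infinite}.

\begin{case}{2}
The prime $\ell$ equals $p$.
\end{case}

This case is well known.  By Theorem \ref{theorem:solomontits} and \S \ref{section:opposition}(b), the module $\St(\bG;\bbF_p)$ is free over the group algebra of the Sylow
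$p$-subgroup $U$ from \S \ref{section:orders}.  The transfer then shows that $\HH_i(G;\St(\bG;\bbF_p)) = 0$ for $i>0$.

For $i=0$ we recall the argument of \cite[Lemma 3.2]{MPP}.  Let $\pi$ be a panel and let $\bL$ be a Levi factor of $\bP_{\pi}$.  By Lemma \ref{lemma:reeder}, the coinvariants
$\St_G$ are a quotient of $(\St_{\pi})_L$.  The group $L$ acts $2$-transitively on $\Ch(\pi)$, so the generators $C-C'$ of $\St_{\pi}$ all have the same image $x$ in
$(\St_{\pi})_L$.  There are at least three chambers in $\Ch(\pi)$, and the relation $C-C'' = (C-C')+(C'-C'')$ gives $x = 2x$.  Hence $\St_G = 0$.
\end{proof}

\part{Sharpness (Theorem \ref{main:sharp})}
\label{part:sharp}

\section{A class in degree equal to the rank}
\label{section:sharp}

Our last task is to produce a nonzero class in degree $n$.  It comes from a lattice in a split torus, acting on the apartment that it fixes.

\begin{restatesharp}
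Let $\bG$ be a reductive group of semisimple rank $n$ over a field $k$ that is not algebraic over a finite
field.  Then $\HH_n(\bG(k);\St(\bG))$ contains an element of infinite order.
\end{restatesharp}
\begin{proof}
The hypothesis on $k$ provides an element $t \in k^{\times}$ of infinite order, and thus a homomorphism $\nu\colon k^{\times} \rightarrow \Q$ with $\nu(t) = 1$.  Let $\bT$ be a
maximal split torus with relative Weyl group $W$, let $C$ be a chamber of its apartment, and let $\bB = \bP_C$.  We construct a class and then detect it.

\begin{step}{1}
We construct $\xi \in \HH_n(G;\St)$ and compute its image in $\HH_n(B;\Z)$.
\end{step}

Let $\Lambda \cong \Z^n$ be the lattice of cocharacters of $\bT$ with values in the derived group of $\bG$.  The group $W$ acts on $\Lambda$ as a reflection group, and
we write $(-1)^w$ for the determinant of $w$.  Define $\iota\colon \Lambda \rightarrow T$ by $\iota(\lambda) = \lambda(t)$.  The apartment class
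\[a = \sum_{w \in W} (-1)^w\, wC \in \St \subset \Z[G/B]\]
is fixed by $T$.  The homomorphism $\iota$ and the map of coefficients $1 \mapsto a$ take a generator $[\Lambda]$ of $\HH_n(\Lambda;\Z) \cong \Z$ to a class $\xi \in \HH_n(G;\St)$.

Consider the image of $\xi$ in $\HH_n(G;\Z[G/B]) \cong \HH_n(B;\Z)$.  Each chamber $wC$ is fixed by $T$, so this image is the signed sum of the images of $[\Lambda]$ under the
pairs $(\iota,\, 1 \mapsto wC)$.  Conjugating by a representative of $w^{-1}$ does not change such a class, and replaces the pair by $(\iota \circ w^{-1},\, 1 \mapsto C)$.
Since $w^{-1}$ multiplies $[\Lambda]$ by $(-1)^w$, the signs cancel.  The image of $\xi$ is therefore $|W|\, \iota_{\ast}[\Lambda]$.

\begin{step}{2}
The class $\iota_{\ast}[\Lambda] \in \HH_n(B;\Z)$ has infinite order.
\end{step}

The torus $\bT$ is central in the reductive group $Z_{\bG}(\bT)$, which is a quotient of $\bB$.  Hence the $k$-characters of $\bB$ restrict to a finite-index subgroup of the
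character group of $\bT$.  Given a basis $\lambda_1,\ldots,\lambda_n$ of $\Lambda$, we can thus choose $k$-characters $\chi_1,\ldots,\chi_n$ of $\bB$ such that
$c = \det(\langle \chi_i,\lambda_j \rangle)$ is nonzero.  The cup product of the classes $\nu \circ \chi_i \in \HH^1(B;\Q)$ takes the value $\pm c$ on $\iota_{\ast}[\Lambda]$.
This completes Step 2, and shows that $\xi$ has infinite order.
\end{proof}

\begin{remark}
\label{remark:finitesharp}
Suppose that $\bG$ is split over $\bbF_q$, and that $q-1$ has a prime factor $\ell$ dividing neither $|W|$ nor the determinant of the Cartan matrix.  In the proof above, take $t$ to be a
generator of $\bbF_q^{\times}$, take $\nu$ to have values in $\bbF_{\ell}$, take $\Lambda$ to be the coroot lattice, and take the $\chi_i$ to be the simple roots.  The same computation then
shows that $\HH_n(\bG(\bbF_q);\St(\bG)) \neq 0$.
\end{remark}

\end{document}
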